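\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Hambar}{\overline{\mathrm{Ham}}}
\newcommand{\Hamhat}{\widehat{\mathrm{Ham}}}
\newcommand{\Sympbar}{\overline{\mathrm{Symp}}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\wt}{\widetilde}
\renewcommand{\leq}{\leqslant}
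\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Hamiltonian homeomorphisms of four-manifolds:\\ the spectral norm and essential spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the spectral norm is $C^0$-continuous on every closed symplectic four-manifold. We also prove that, on every such manifold, the inclusion of the group of Hamiltonian diffeomorphisms in its $C^0$-closure is split injective on all homotopy groups. In particular, every essential Hamiltonian loop stays essential among Hamiltonian homeomorphisms, and the Seidel morphism extends to loops of such homeomorphisms. We assume nothing about the periods, the Chern class or the fundamental group.

Both results rest on a $C^0$ local contractibility theorem for symplectic embeddings, which we obtain from a torus trick performed on a Heisenberg nilmanifold.
\end{abstract}

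\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold. The group $\Ham(M,\omega)$ of its Hamiltonian diffeomorphisms is dense in two larger groups. One is its closure $\Hambar(M,\omega)$ among homeomorphisms, for the $C^0$ topology. The other is its completion $\Hamhat(M,\omega)$ for the spectral norm $\gamma$. Humili\`ere, Jannaud and Leclercq \cite{HJL} began to investigate the effect on fundamental groups of the inclusions
\[\iota:\Ham(M,\omega)\to\Hambar(M,\omega),\qquad j:\Ham(M,\omega)\to\Hamhat(M,\omega).\]
They showed that, on rational manifolds, the loops detected by the valuation of their Seidel elements stay essential in $\Hamhat(M,\omega)$. Their conclusions carry over to $\Hambar(M,\omega)$ when $\gamma$ is $C^0$-continuous. This continuity is known for complex projective spaces, but it is only conjectured in their other examples.

Two questions underlie that work. Is $\gamma$ continuous for the $C^0$ topology? And how much of the topology of $\Ham(M,\omega)$, detected by Floer theory or not, survives in $\Hambar(M,\omega)$? We answer both in dimension four. \emph{From now on, $\dim M=4$.}

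\subsection{Main results}

\begin{theo}\label{theo:gamma}
On every closed symplectic four-manifold, and for every field of coefficients, the spectral norm is $C^0$-continuous. Hence $j$ extends to a continuous morphism $\Hambar(M,\omega)\to\Hamhat(M,\omega)$.
\end{theo}

Continuity of $\gamma$ was proved by Viterbo for $\R^{2n}$ \cite{Vit}, by Seyfaddini for surfaces \cite{Sey}, by Buhovsky, Humili\`ere and Seyfaddini for symplectically aspherical manifolds \cite{BHS}, by Shelukhin for $\C P^n$ \cite{She}, and by Kawamoto for negatively monotone manifolds \cite{Kaw}. To our knowledge, Theorem~\ref{theo:gamma} is new already for $S^2\times S^2$ and for the blow-ups of $\C P^2$.

Our second result concerns all homotopy groups. The groups $\Ham$ and $\Symp$ carry the $C^\infty$ topology, and their closures $\Hambar$ and $\Sympbar$ carry the $C^0$ topology.

\begin{theo}\label{theo:split}
On every closed symplectic four-manifold and for every $k\geq0$, the morphisms
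\[\pi_k\big(\Ham(M,\omega)\big)\to\pi_k\big(\Hambar(M,\omega)\big),\qquad
\pi_k\big(\Symp(M,\omega)\big)\to\pi_k\big(\Sympbar(M,\omega)\big)\]
admit left inverses. In particular, they are injective.
\end{theo}

\begin{corol}
The Seidel morphism of a closed symplectic four-manifold extends to a morphism defined on $\pi_1\big(\Hambar(M,\omega)\big)$.
\end{corol}

\begin{example}
For a non-monotone $S^2\times S^2$ or a one-point blow-up of $\C P^2$, the group $\pi_1(\Ham)$ has an infinite cyclic direct summand \cite{AM}. This group is also a direct summand of $\pi_1(\Hambar)$, whether or not the ratio of the areas is rational.
\end{example}

In dimension four, the injectivity of $\iota_*$ on $\pi_1$ is obtained in \cite{HJL} for $\C P^2$. In degree $0$, Jannaud \cite{Jan} detected Dehn--Seidel twists of Liouville domains in $\pi_0(\Sympbar)$. Atallah, Mak and Wu \cite{AMW} proved that $\Ham$ is a $C^0$-connected component of $\Symp$ for most positive rational surfaces.

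\begin{remark}
We do not prove that $\iota_*$ is surjective, nor that $\Ham(M,\omega)$ is locally path-connected in the $C^0$ topology. The isotopies we construct are $C^0$-small only away from a thin neighborhood of a $2$-complex.
\end{remark}

\subsection{The method}

A \emph{domain} is a compact submanifold of codimension zero with boundary. For a domain $K$ in a symplectic manifold $X$ with a Riemannian metric, let $\I_\eps(K,X)$ be the space of symplectic immersions $K\to X$ which move every point by less than $\eps$. Our main tool is a symplectic counterpart of the local contractibility theorem of Edwards and Kirby \cite{EK}.

\begin{prop}\label{prop:LC}
Let $X$ be a connected symplectic four-manifold with the homotopy type of a finite graph, and let $K\subset X$ be a domain. There are a domain $L\supset K$ and constants $C,\eps_0>0$ such that, for $\eps<\eps_0$ and $k\geq0$, every map $S^k\to\I_\eps(L,X)$ can be contracted to the inclusion in $\I_{C\eps}(K,X)$.
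\end{prop}

Kirby's torus trick \cite{Kir} cannot be used as it stands, since a punctured symplectic four-torus is not exact and so does not immerse symplectically in $\R^4$. We use instead a slice of the symplectization of a Heisenberg nilmanifold. It immerses in $\R^4$, it compactifies to a ruled surface, and its universal cover has conformally symplectic dilations. Using dilations to gain control is an idea of Farrell and Hsiang \cite{FH}. A different variant of the torus trick was applied to topological symplectic manifolds by Cristofaro-Gardiner and Zhang \cite{CGZ}.

Proposition~\ref{prop:LC} controls a $C^0$-small symplectomorphism away from a $2$-complex $\Delta\subset M$ with symplectic $2$-cells, which we construct in Lemma~\ref{lem:Delta}. The next two statements show that what happens near $\Delta$ is invisible to homotopy groups and to the spectral norm.

\begin{prop}\label{prop:thin}
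Every open neighborhood $U'$ of $\Delta$ contains an open neighborhood $U$ such that $\Symp_c(U)\to\Symp_c(U')$ is trivial on all homotopy groups, including $\pi_0$.
\end{prop}

\begin{prop}\label{prop:spectral}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $(f_t)$ be a Hamiltonian isotopy of $M$ starting at the identity. Assume that, for all $x$ and $t$, either $d(x,f_t(x))<\delta$, or both $x$ and $f_t(x)$ lie within $\delta$ of $\Delta$. Then $\gamma(f_1)\leq\eta$.
\end{prop}

Proposition~\ref{prop:thin} is in the spirit of the work of Coffey \cite{Cof} on isotropic skeleta. Proposition~\ref{prop:spectral} combines arguments of \cite{Sey} and \cite{BHS} with the stable displaceability of non-Lagrangian submanifolds, which goes back to \cite{LS,Pol}. The three propositions are proved in Sections~\ref{sec:LC}, \ref{sec:thin} and \ref{sec:spectral}, and the theorems in Section~\ref{sec:proofs}.

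\section{Preliminaries}

We write $G=\Symp(M,\omega)$ and $\overline G=\Sympbar(M,\omega)$. Spaces of smooth maps always carry the $C^\infty$ topology; the $C^0$ distance only serves to define subsets of them. A compact family of compactly supported maps has a common compact support. Families parametrized by a compact manifold are assumed smooth when convenient. An immersion is \emph{conformal} if it multiplies the symplectic form by a positive constant. We write $B(a)\subset\C$ for the open disc of area $a$.

\subsection{Maps close to an inclusion}\label{sec:small}

Let $K\subset\Int L$ be domains. We will use three elementary facts.
\begin{enumerate}[label=(\alph*)]
\item For small $\eps$, every $e\in\I_\eps(L,X)$ is injective on $K$, and $K\subset e(L)$. Indeed, $e$ is an orientation-preserving local diffeomorphism of degree one over the points near $K$.
\item Two $C^1$-close symplectic immersions of $L$ are canonically joined, on $K$, by a path of symplectic immersions close to them. One scales the closed $1$-form given by a Weinstein neighborhood of the diagonal.
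\item Let $\phi:L\to X'$ be an equidimensional conformal immersion with $|d\phi(v)|\geq c|v|$. If $v:K\to X'$ is $\eps$-close to $\phi$, with $\eps$ small, then lifting short geodesics gives a map $e:K\to L$, which is $\eps/c$-close to the inclusion, with $\phi\circ e=v$. Taking $v=f\circ\phi$, where $f$ is symplectic and $\eps$-close to the identity near $\phi(K)$, defines the \emph{pull-back} $\phi^*f\in\I_{\eps/c}(K,L)$. It is functorial and continuous in $(\phi,f)$. No upper bound on $d\phi$ is needed.
\end{enumerate}

For $e\in\I_\eps(K,M)$, let $\Fl(e)\in H^1(K;\R)$ be the class giving the area swept by loops under the geodesic homotopy from the inclusion to $e$. It is additive under composition of small maps. The flux of a path in $\I_\eps(K,M)$ is the difference of the values of $\Fl$ at its ends.

\begin{lemma}\label{lem:flux}
For $e\in\I_\eps(L,M)$, the class $\Fl(e|_K)$ tends to $0$ with $\eps$, uniformly in $e$.
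\end{lemma}

\begin{proof}
The group $H_1(K)$ is generated by loops lying on finitely many embedded Lagrangian tori $T\subset\Int K$. In a Weinstein neighborhood, $e(T)$ is an embedded Lagrangian torus in $T^2\times\{|p|<C\eps\}$, with Liouville class $\xi=\pm\Fl(e)|_T$. Its translate by $-\xi$ is exact, so it meets the zero section \cite{Gro}. Hence $|\xi|<C\eps$.
\end{proof}

Let $G_K\subset G$ be the pointwise stabilizer of $K$, and let $\E(K)=G/G_K$ be the space of restrictions $g|_K$. Let $Q_K$ be the cokernel of $H^1(M;\R)\to H^1(K;\R)$. We use the isotopy extension theorem \cite{Ban} in the following parametric form. The map $G\to\E(K)$ is a fibration. A family of symplectic embeddings $K\to M$, parametrized by a connected polyhedron, is a continuous family in $\E(K)$ provided that one member lies in $\E(K)$ and that the flux of every path in the family vanishes in $Q_K$.

\subsection{Regular homotopies}

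We need Gromov's $h$-principle for equidimensional symplectic immersions of large domains, and not only of neighborhoods of polyhedra. We include a proof.

\begin{lemma}\label{lem:moser}
Let $(\omega_t)_{t\in[0,1]}$ be cohomologous symplectic forms on a manifold $W$, and let $K\subset W$ be a domain. There are a path of immersions $a_u:K\to W$ starting at the inclusion and a function $t(u)$ going from $0$ to $1$ such that $a_u^*\omega_{t(u)}=\omega_0$.
\end{lemma}

\begin{proof}
We first show that, for a fixed symplectic form, the inclusion of a neighborhood of $K$ is joined by symplectic immersions $\rho_u$ to an immersion $\rho_1$ with $\rho_1(K)\subset\Int K$.

Choose finitely many disjoint small discs $D_i\subset\partial K$, transverse to the characteristics, whose interiors meet every characteristic. Disjointness is obtained by subdividing the discs and shifting the pieces along the characteristic flow $\varphi^t$. Near $D_i$, take Darboux coordinates $(x,y,z)$ with $K=\{x\leq0\}$ and $D_i\subset\{x=y=0\}$, on disjoint boxes where $|x|,|y|\leq c$. Put
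\[O_i=\{|x|,|y|<c/2,\ z\in\Int D_i\}.\]
There are $T>0$ and a function $b\geq0$ on $\partial K$, supported in $\bigcup O_i$, such that $\bar b=\frac1T\int_0^Tb\circ\varphi^t\,dt$ is positive. The function $h=\frac1T\int_0^T(T-t)\,b\circ\varphi^t\,dt$ has derivative $\bar b-b$ along the flow. So the Hamiltonian vector field of an extension of $\pm h$ points strictly into $K$ outside the support of $b$. Its flow for a short time takes $K$ to a compact set $K_1\subset\Int K\cup\bigcup O_i$.

For small $\kappa>0$, the part of $K_1$ in the $i$-th box where $x\geq-\kappa$ is contained in $O_i$. Consider the rectangle $[-\kappa,c/2]\times[-c/2,c/2]$. It admits a regular homotopy through area-preserving immersions into $(-c,c)^2$, fixed near the side $x=-\kappa$, which ends in $\{x<0\}$. To see this, retract it towards that side, restore the lost area by a finger winding around an annulus in $\{x<0\}$, and apply Moser's lemma. Apply this homotopy, times the identity in $z$, to the above parts of $K_1$, and keep the rest of $K_1$ fixed. This gives $\rho_u$.

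Now fix $s$, and construct $\rho_u$ for $\omega_s$. For $t$ near $s$, Moser's flow $\mu_t$, with $\mu_t^*\omega_t=\omega_s$, is defined near any given compact set and is close to the identity. For $t,t'$ near $s$, follow first $\mu_t\rho_u\mu_t^{-1}$, and then $\mu_{t''}\rho_1\mu_t^{-1}$ with $t''$ going from $t$ to $t'$. This path ends at a symplectic immersion $(K,\omega_t)\to(\Int K,\omega_{t'})$. Since the image lies in $K$, such paths can be composed, and finitely many of them lead from $0$ to $1$.
\end{proof}

\begin{corol}\label{cor:h}
Let $K$ be a domain in an open symplectic four-manifold $W$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Let $\phi:W\to X$ and $\psi:W'\to X$ be a symplectic and a conformal immersion of four-manifolds. If $\phi$ is homotopic to a map which factors through $\psi$, then $\phi|_K$ is joined by symplectic immersions to $\psi\circ j$, for some conformal immersion $j:K\to W'$.
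\item If $W$ is exact and $TW$ is symplectically trivial, then $K$ immerses symplectically in $\R^4$.
\end{enumerate}
\end{corol}

\begin{proof}
(i) A homotopy from $\phi$ to $\psi\circ j_0$ yields an isomorphism $TW\simeq j_0^*TW'$. By the Smale--Hirsch theorem \cite{EM}, there is a smooth regular homotopy $\phi_t$ from $\phi$ to some $\psi\circ j_1$. Apply Lemma~\ref{lem:moser} to the forms $\phi_t^*\omega$ and take $\phi_{t(u)}\circ a_u$.

(ii) By Smale--Hirsch, there is an immersion $\phi:W\to\R^4$ such that $\phi^*\omega_{\mathrm{st}}$ is homotopic to $\omega$ through non-degenerate forms. By Gromov's $h$-principle for symplectic forms on open manifolds \cite{EM}, they are joined by exact symplectic forms. Apply Lemma~\ref{lem:moser}.
\end{proof}

\subsection{Ruled surfaces}\label{sec:ruled}

Let $P$ be a symplectic $S^2$-bundle over a surface of positive genus. For every compatible almost complex structure $J$, the $J$-spheres in the fiber class form a fibration, the \emph{$J$-ruling}, which depends smoothly on $J$ \cite{McD,Wen}. A $J$-holomorphic surface $D$ which is homologically a section meets each fiber once and transversally. The ruling then defines a projection $\pi:P\to D$.

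\begin{lemma}\label{lem:ruling}
Let $p$ be a tubular projection onto $D$ whose differential along $D$ is complex linear. One can modify $\pi$, in an arbitrarily small neighborhood of $D$ and only where $\pi\neq p$, into a fibration by symplectic spheres which equals $p$ near $D$. This can be done in compact families.
\end{lemma}

\begin{proof}
Let $\varrho$ be the distance to $D$. Choose a cut-off $\chi(\varrho)$ which vanishes near $0$, equals $1$ outside a small interval, and has $\varrho|\chi'|$ uniformly small. Put $\pi'=\exp_p(\chi\exp_p^{-1}\pi)$. Where $\pi'\neq\pi$, the differential $d\pi'$ is close to $(1-\chi)\,dp+\chi\,d\pi$ taken at the nearest point of $D$. The latter is a complex linear projection onto $TD$. So $\pi'$ is a submersion with symplectic fibers.
\end{proof}

We also use Thurston's observation. Let $\omega$ and $\omega+d\beta$ be symplectic forms on a fibration $p$ by surfaces over a surface with area form $\sigma$. Assume that both are positive on the fibers, that $\beta$ has compact support, and that $\omega\wedge p^*\sigma$ and the squares of both forms define the same orientation. Then, for $T$ large,
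\begin{equation}\label{eq:thurston}
\omega+s\,d\beta+t\,p^*\sigma\ \text{ is symplectic if } (s=1,\ t\geq0)\ \text{ or }\ (0\leq s\leq1,\ t=T).
\end{equation}

\subsection{Spectral invariants}\label{sec:SI}

We use Floer homology on products of closed symplectic manifolds of dimension at most four. This requires no virtual techniques. For a generic $J$ on each factor, non-constant holomorphic spheres have positive Chern number, and those of Chern number one are isolated. For the product structure, non-constant spheres thus have positive Chern number, and those of Chern number one sweep out a set of codimension two. These are the properties needed in \cite{HS}, where $J$ is fixed and transversality is achieved by perturbing the Hamiltonian.

Let $c(H)$ be the spectral invariant of the fundamental class, and put $\wt\gamma(H)=c(H)+c(\overline H)$, where $\overline H$ generates the inverse isotopy. The number $\wt\gamma(H)$ depends only on the class of the isotopy in the universal cover of $\Ham$, and $\gamma(f)$ is its infimum over the lifts of $f$. We need three properties.
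\begin{enumerate}[label=(S\arabic*)]
\item The invariant $c$ is continuous for the uniform norm, and $\wt\gamma(\id)=0$. Inserting an isotopy of Hofer length $\ell$ in a product of isotopies changes $\wt\gamma$ by at most $\ell$.
\item If $H$ is non-degenerate, then $c(H)$ belongs to the action spectrum of $H$ \cite{Ush}, which is countable.
\item We have $c(H_1\oplus H_2)=c(H_1)+c(H_2)$. Indeed, for split data, the filtered Floer complex and the fundamental class are tensor products, so the product formula of \cite[Section 5]{EP} applies.
\end{enumerate}

\subsection{The complex $\Delta$}

\begin{lemma}\label{lem:Delta}
There are a connected, piecewise smooth $2$-complex $\Delta\subset M$ and a connected open set $X\subset M$, homotopy equivalent to a finite graph, such that:
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Delta$ is the union of a graph $\Gamma$ with smooth edges and of finitely many open $2$-cells $\sigma_i$, each of which is a symplectic submanifold;
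\item $\pi_2(\Delta)=0$;
\item the inclusion $M\setminus\Delta\to M$ is homotopic to a map into $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the complement of the $2$-skeleton of a smooth triangulation. It retracts onto the dual graph. In a small ball around the barycenter of each triangle, add a handle to the triangle. This gives a complex $\Delta$, made of a graph and of punctured tori attached along embedded cycles. The attaching circles are $\pi_1$-injective on both sides, so $\Delta$ is aspherical.

In each ball, the complement of the original triangle is homotopy equivalent to a circle. The linking number with the modified triangle therefore extends the identity map outside the balls to a map $M\setminus\Delta\to X$ which preserves each ball. This proves (iii).

Finally, move everything by a generic small diffeomorphism. By jet transversality, the restriction of $\omega$ to each punctured torus then vanishes along finitely many smooth arcs and circles. Triangulate the punctured tori so that these curves lie in the $1$-skeleton, and let $\Gamma$ be the union of the $1$-skeleta.
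\end{proof}

\section{Proof of Proposition~\ref{prop:LC}}\label{sec:LC}

Let $\HH=\R^3$ be the Heisenberg group, with law
\[(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'-xy').\]
The form $\alpha=dz+x\,dy$ is left invariant. Let $\Lambda=\Z^3$ and $Y=\Lambda\backslash\HH$, which is a circle bundle over $T^2$. We endow $\wt S=\HH\times(0,\infty)$ and $S=Y\times(0,\infty)$ with the Liouville form $\lambda=r\alpha$ and the metric $dx^2+dy^2+\alpha^2+dr^2$. We call the fibers of $p:S\to T^2$ the \emph{standard annuli}. For $R\geq1$, the map
\[E_R(x,y,z,r)=(Rx,Ry,R^2z,r)\]
is conformal and preserves $r$. It acts on $\HH$ as an automorphism which expands lengths by a factor at least $R$.

\subsection{Cutting off on the nilmanifold}

The following lemma cuts off a small embedding. It gives control on the coordinate $r$ only.

\begin{lemma}\label{lem:cutoff}
Let $f_b:Y\times[\frac12,9]\to S$ be a family of embeddings, parametrized by a compact manifold, with $f_b^*\lambda-\lambda$ exact. Assume that they move points by less than $\eps$, which is smaller than a universal constant. Then there is a family of embeddings $g_b:Y\times[\frac12,9]\to S$, with $g_b^*\lambda-\lambda$ exact and $|r\circ g_b-r|\leq3\eps$. It has $\Lambda$-equivariant lifts $\wt g_b$ which equal the small lift $\wt f_b$ of $f_b$ for $r\leq3$, and the identity for $r\geq3+2\eps$.
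\end{lemma}

\begin{proof}
Put $r_1=3+2\eps$ and $Z=Y\times[3,r_1]$. Let $Z_b\subset Y\times[3-\eps,r_1]$ be the region between $f_b(Y\times3)$ and $Y\times r_1$. We look for symplectomorphisms $Z\to Z_b$ equal to $f_b$ near the bottom and to the identity near the top.

\emph{Step 1: a fibration by symplectic annuli.} Collapsing the characteristics of $\partial Z_b$ gives a closed symplectic manifold $P_b$. It contains disjoint symplectic tori $D_-$ and $D_+$, of areas $3$ and $r_1$ and of self-intersections $-1$ and $+1$. The inclusion of $f_b(Y\times3)$ in $S$ is a homotopy equivalence, so by excision its inclusion in $Z_b$ is a homology equivalence. Hence $\chi(P_b)=0$, the maps $H_1(D_\pm)\to H_1(P_b)$ are isomorphisms, and $b_2(P_b)=2$. By adjunction, $c_1$ is dual to $D_-+D_+$, so $c_1\cdot[\omega]>0$.

By Liu's theorem \cite{Liu}, a closed symplectic four-manifold with $c_1\cdot[\omega]>0$ is a blow-up of a rational or ruled surface. In view of its Betti numbers, $P_b$ is an $S^2$-bundle over a torus, and $D_\pm$ are homologically sections. Choose structures $J_b$ which are standard near $D_\pm$, and apply Lemma~\ref{lem:ruling} along both tori. We get a fibration of $Z_b$ by symplectic annuli. They are the images under $f_b$ of the standard annuli near the bottom, and they are standard near the top.

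\emph{Step 2: a smooth trivialization.} In $\wt S$, the annuli lift to strips. The strip issued from $\wt f_b(q\times\R\times3)$, where $q\in\R^2$, ends on a line $h_b(q)\times\R\times r_1$. The diffeomorphism $h_b$ of $\R^2$ commutes with $\Z^2$, and the group of such diffeomorphisms is contractible \cite{EE}. We suspend isotopies from $h_b$ to the identity in a thin collar of the top. The new annuli are symplectic, since in that collar they are unions of Reeb circles and are transverse to the levels of $r$. We may thus assume that $h_b=\id$.

The identity component of the group of diffeomorphisms of an annulus, relative to its boundary, is contractible. Hence there is a family of diffeomorphisms $\Phi_b:Z\to Z_b$ which send the standard annuli to our annuli, and whose lifts equal $\wt f_b$ near the bottom and the identity near the top.

\emph{Step 3: correcting the form.} By exactness of $f_b$, we have $\Phi_b^*\omega=\omega+d\beta_b$, with $\beta_b$ supported in $\Int Z$. This form is positive on the standard annuli, so \eqref{eq:thurston} applies with $p^*\sigma=d\alpha$. Put $c_t=3/(3+t)$ and $\mu_t(y,r)=(y,c_t(r+t))$. Then $\mu_t(Z)\subset Z$ and $\mu_t^*\omega=c_t(\omega+t\,d\alpha)$. Therefore, as $(s,t)$ runs from $(1,0)$ to $(1,T)$ and then to $(0,T)$, the forms
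\[\omega+s\,c_t\,d(\mu_{t*}\beta_b)\]
are symplectic on $Z$. They join $\Phi_b^*\omega$ to $\omega$ and have primitives which are standard near $\partial Z$. Moser's argument gives diffeomorphisms $m_b$, isotopic to the identity relative to a neighborhood of $\partial Z$, such that $\Phi_b m_b$ is symplectic.

Extend $\Phi_b m_b$ by $f_b$ below $Z$ and by the identity above $Z$. The resulting $g_b$ is exact because it is so for $r\leq3$.
\end{proof}

\subsection{Expanding immersions}

Choose compact handlebodies $N_0\subset\Int N_1$ and $N_1\subset\Int N$ in $\HH$, each a deformation retract of the next, and a homotopy equivalence $N\to X$. The pull-back of $TX$ to $N$ is symplectically trivial. So there is a smooth family of conformal embeddings $\chi_n$ of a closed ball $\mathbb B\subset\R^4$ in $X$, indexed by $n\in N$ and all with the same factor, such that $n\mapsto\chi_n(0)$ is this homotopy equivalence. By Corollary~\ref{cor:h}(ii) and rescaling, there is a conformal immersion $\Psi:Y\times[\frac14,10]\to\Int\mathbb B$. Put $\Psi_n=\chi_n\circ\Psi$, and let
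\[A=N_0\times[1,2],\qquad A^+=N_1\times[\tfrac23,\tfrac{17}2].\]

Let $(u_n)_{n\in N}$ be a smooth family of maps defined on a compact slice of $S$, which we lift to $\wt S$. We make the parameter vary slowly by setting
\[u^R(h,r)=u_{E_R^{-1}(h)}(h,r),\qquad h\in E_R(N).\]
The symbol $O(1/R)$ will denote a bound on all derivatives, uniform with respect to the invariant metric of $\wt S$. The derivatives of $h\mapsto E_R^{-1}(h)$ along left-invariant vector fields are $O(1/R)$. So on each ball of fixed radius, $u^R=u_n+O(1/R)$ for a suitable $n$.

Assume moreover that the total map $(n,y,r)\mapsto u_n(y,r)$ pulls the symplectic form back to $c\,d\lambda+d\beta$, where $c>0$ is constant and $\beta$ vanishes on the slices $\{n=\mathrm{const}\}$. Then $u^R$ pulls it back to $c\,d\lambda+d\beta^R$, with $\beta^R=O(1/R)$. For $R$ large, Moser's argument along the linear path of forms gives a map $m_R=\id+O(1/R)$, defined near $E_R(A^+)$ and depending smoothly on $R$, such that
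\begin{equation}\label{eq:adiabatic}
u^{[R]}:=u^R\circ m_R\quad\text{satisfies}\quad (u^{[R]})^*\omega=c\,d\lambda .
\end{equation}

The assumption holds for the family $\Psi_n$, since $\omega$ pulls back to an exact form on $N\times\mathbb B$ and $\mathbb B$ is simply connected. We obtain conformal immersions
\[\phi_R=\Psi^{[R]}\circ E_R:A^+\to X,\qquad R\geq R_0 .\]
They satisfy $|d\phi_R(v)|\geq c'|v|$ with $c'$ independent of $R$, because $E_R$ does not decrease lengths. Moreover, $\phi_{R_0}:\Int A\to X$ is a homotopy equivalence.

\subsection{The contraction}

Let $K^+$ be a domain containing $K$ in its interior. By Corollary~\ref{cor:h}(i), its inclusion in $X$ is joined by symplectic immersions to $\phi_{R_0}\circ j$, for some $j:K^+\to\Int A$. Let $L$ contain in its interior the image of this path and the images of all the $\chi_n$. Below, $C$ denotes constants which depend only on these choices.

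Let $f_b\in\I_\eps(L,X)$, $b\in S^k$. Pulling back along the path deforms $f_b|_K$ to $j^*\phi_{R_0}^*f_b$ within $\I_{C\eps}(K,X)$. So it suffices to contract the family $\phi_{R_0}^*f_b$ in $\I_{C\eps}(A,\wt S)$. By fact (c) of Section~\ref{sec:small}, it is homotopic there to $\phi_R^*f_b$, for $R$ as large as we wish.

The maps $f_{b,n}=\Psi_n^*f_b$ are embeddings of $Y\times[\frac12,9]$ which move points by less than $C\eps$. They are exact, because they are pulled back from a ball and are homotopic to the inclusion. Lemma~\ref{lem:cutoff}, with parameters $(b,n)$, provides maps $\wt g_{b,n}$. By their exactness, the construction \eqref{eq:adiabatic} applies to them and yields symplectic maps $\wt g_b^{[R]}$. The following holds as $R\to\infty$, where the implied constants may depend on the family $(f_b)$.
\begin{enumerate}[label=(\roman*)]
\item Near $E_R(A)$, we have $\wt g_b^{[R]}=E_R\,(\phi_R^*f_b)\,E_R^{-1}+O(1/R)$. Indeed, on a ball of fixed radius both sides are $O(1/R)$-close to the same $\wt f_{b,n}$.
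\item Near $E_R(N_0\times[4,8])$, we have $\wt g_b^{[R]}=\id+O(1/R)$.
\item The map $\wt g_b^{[R]}$ changes $r$ by at most $C\eps+O(1/R)$. It moves the $\HH$-coordinate by a bounded distance, since the $\wt g_{b,n}$ form a compact family of $\Lambda$-equivariant maps.
\end{enumerate}

Put $F_b=E_R^{-1}\,\wt g_b^{[R]}\,E_R$. By (iii), and since $E_R^{-1}$ contracts $\HH$ by a factor at least $R$, the symplectic map $F_b$ moves points by less than $C\eps$ once $R$ is large. We now perform three homotopies in $\I_{C\eps}(A,\wt S)$.

First, by (i) and fact (b), applied with a $\HH$-invariant Weinstein neighborhood and conjugated by $E_R$, the family $\phi_R^*f_b$ is homotopic to $F_b|_A$. Second, we conjugate $F_b$ by the conformal maps $(h,r)\mapsto(h,\tau r)$, with $\tau$ going from $1$ to $4$. The resulting family on $A$ only involves the restriction of $F_b$ to $N_0\times[4,8]$. Third, by (ii) and fact (b), this family is homotopic to the inclusion. \hfill$\square$

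\section{Proof of Proposition~\ref{prop:thin}}\label{sec:thin}

We first treat a neighborhood of the graph $\Gamma$. We then remove a transverse disc from each $2$-cell and push what remains towards $\Gamma$. Finally, we use holomorphic curves to reduce to maps which fix these discs. We may assume that $U'$ is a regular neighborhood of $\Delta$.

\subsection{A neighborhood of the graph}

The next lemma goes back to Gromov \cite{Gro} for the disc and to Evans \cite{Eva} for the annulus.

\begin{lemma}\label{lem:product}
Let $F$ be a compact connected surface with non-empty boundary and with an area form $\sigma$. Then all homotopy groups of $\Symp_c(\Int F\times B(a))$ vanish.
\end{lemma}

\begin{proof}
Let $(g_b)_{b\in S^k}$ be a family in this group. Embed $F$ in a closed surface $\Sigma$ of positive genus, and write $S^2=B(a)\cup\infty$. Let $J_0$ be a product structure on $\Sigma\times S^2$. Extend the family $g_{b*}J_0$ to $b\in D^{k+1}$, by structures equal to $J_0$ outside a compact subset of $\Int F\times B(a)$. Lemma~\ref{lem:ruling}, applied along $\Sigma\times\infty$, gives fibrations $\pi_b$ of $\Int F\times B(a)$ by symplectic discs. They equal the projection $p$ outside a compact set, and $\pi_b=p\circ g_b^{-1}$ for $b\in S^k$.

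By Smale's theorem \cite{Sma}, the family $g_b$ extends to compactly supported diffeomorphisms $\Phi_b$, $b\in D^{k+1}$, with $\pi_b\circ\Phi_b=p$. Since $H^2_c(\Int F\times B(a))=0$, we can write $\Phi_b^*\omega=\omega+d\beta_b$, with $\beta_b$ compactly supported and $\beta_b=0$ for $b\in S^k$.

Let $\widehat F$ be a Liouville completion of $F$, and consider the forms \eqref{eq:thurston} on $\widehat F\times\C$. The Liouville flow of $\widehat F$ identifies $\omega+t\,p^*\sigma$ with $\omega$. We thus get a path of symplectic forms from $\Phi_b^*\omega$ to $\omega$, standard at infinity, and constant for $b\in S^k$. By Moser's argument, $(g_b)$ is null-homotopic in $\Symp_c(\widehat F\times\C)$. Conjugating by the backward Liouville flow of the product brings the null-homotopy into $\Int F\times B(a)$.
\end{proof}

\begin{lemma}\label{lem:V}
There is an open set $V$ with $\Gamma\subset V\subset U'$ such that all homotopy groups of $\Symp_c(V)$ vanish.
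\end{lemma}

\begin{proof}
Attach ribbons to a small symplectic disc, to get an embedded symplectic surface $F\subset U'$ with $\pi_1(F)\to\pi_1(U')$ onto. Let $V_0\simeq\Int F\times B(a)$ be a thin tubular neighborhood. A Hamiltonian isotopy of $U'$ moves the vertices of $\Gamma$ into $V_0$. By general position, the edges can then be smoothly isotoped into $V_0$, relative to neighborhoods of the vertices. By inserting $C^0$-small spirals in each edge, we make the area it sweeps vanish at all times. The isotopy then extends to a compactly supported Hamiltonian isotopy of $U'$. Let $V$ be the preimage of $V_0$.
\end{proof}

\subsection{Pushing the punctured cells}

Choose closed discs $D_i\subset\sigma_i$ so large that $\Delta\setminus\bigcup\Int D_i\subset V$. Choose disjoint symplectic tubes $D_i\times B(a_0)\subset U'$ which meet $\Delta$ in $D_i\times0$. We use coordinates $s\in[0,s_i]$ and $\theta\in\R/\Z$ on $D_i$, with area form $ds\wedge d\theta$, and $w$ on $B(a_0)$. For $a_0$ and $\kappa>0$ small, the part of each tube where $s\geq s_i-\kappa$ lies in $V$. Let $x_i$ be the center of $D_i$, and put $\Phi=\bigcup_i x_i\times B(a_0)$.

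Call a neighborhood of $\Delta$ \emph{adapted} if it is an open regular neighborhood, contained in $U'$, which meets the tubes in $D_i\times B(a)$ for some $a<a_0$. Adapted neighborhoods form a basis of neighborhoods of $\Delta$.

\begin{lemma}\label{lem:push}
For every small enough adapted neighborhood $U_1$, the inclusion $\Symp_c(U_1\setminus\Phi)\to\Symp_c(U')$ is trivial on homotopy groups.
\end{lemma}

\begin{proof}
It suffices to find a path of conformal embeddings $U_1\setminus\Phi\to U'$ from the inclusion to an embedding into $V$. Conjugation by this path then deforms any compact family into $\Symp_c(V)$.

Fix an adapted neighborhood $U_0$. Since $U_0\setminus\Phi$ retracts onto $\Gamma$, the form $\omega$ has there a primitive $\lambda$ whose periods on $\Gamma$ vanish. Let $A_i>0$ be the area of $\sigma_i$. By Stokes' formula, after adding an exact form we have $\lambda=(s-A_i)\,d\theta+\lambda_{\mathrm{st}}(w)$ near $\Phi$. Enlarge $U_0\setminus\Phi$ to a manifold $\widehat U$ by allowing $s$ to take small non-positive values. The closure $\widehat\Delta$ of $\Delta\setminus\Phi$ in $\widehat U$ is compact. The backward Liouville flow $\ell_t$ extends to $\widehat U$, and it strictly increases $s$ near $s=0$.

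We now wind the annuli $\{0\leq s\leq s_i,\ w=0\}$ into $V$. Choose a function $u(s)$, vanishing near $s_i$, with $s_i-\kappa<s+u(s)^2<s_i$ for $0\leq s<s_i$. For an integer $m>0$, the map
\[T(s,\theta,w)=(s+m\pi|w|^2,\ \theta,\ e^{-2\pi im\theta}w)\]
is symplectic. The conjugate by $T$ of the flow of $\pm u(s)\operatorname{Im}(w)/\sqrt{m\pi}$ moves $(s,\theta,0)$ to
\[\Big(s+t^2u(s)^2,\ \theta,\ \frac{t\,u(s)}{\sqrt{m\pi}}\,e^{-2\pi im\theta}\Big).\]
Take $m$ large and cut off the Hamiltonian. We obtain a Hamiltonian isotopy $\psi_t$ of $\widehat U$ such that $\psi_t(\widehat\Delta)$ stays in the closure of $U_0\setminus\Phi$, and $\psi_1(\widehat\Delta)\subset V\cap(U_0\setminus\Phi)$.

For small $\tau>0$, we have $\ell_\tau\psi_t(\widehat\Delta)\subset U_0\setminus\Phi$ for all $t$, and $\ell_\tau\psi_1(\widehat\Delta)\subset V$. By compactness, the same holds for a neighborhood of $\widehat\Delta$, hence for $U_1\setminus\Phi$ if $U_1$ is small. The required path is $\ell_t$, $0\leq t\leq\tau$, followed by $\ell_\tau\psi_t$, $0\leq t\leq1$.
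\end{proof}

\subsection{Straightening the transverse discs}

Fix $U_1$ as in Lemma~\ref{lem:push}, with $a<s_i/2$ for all $i$. The next lemma completes the proof of Proposition~\ref{prop:thin}.

\begin{lemma}
For every small enough neighborhood $U$ of $\Delta$, each compact family in $\Symp_c(U)$ is homotopic in $\Symp_c(U_1)$ to a family in $\Symp_c(U_1\setminus\Phi)$.
\end{lemma}

\begin{proof}
Write $S^2=B(a)\cup\infty$ and consider the open symplectic manifold
\[Z=U_1\cup\bigcup_i\,(\Int D_i\times S^2).\]
It contains the spheres $F_i=x_i\times S^2$, and it is homotopy equivalent to $\Delta\cup\bigcup F_i$. As $\pi_2(\Delta)=0$, the area of every sphere in $Z$ is a multiple of $a$. Let $D_i'=\{s<s_i/2\}$. Fix a compatible structure $J_0$ on $Z$ which is a product on $D_i'\times S^2$. Let $\mathcal J(U)$ be the contractible space of compatible structures equal to $J_0$ outside $U$.

\emph{Confinement.} Let $\mathcal O$ be a relatively compact neighborhood of $\Delta\cup F_i$. We claim that, for $U$ small and $J\in\mathcal J(U)$, every $J$-sphere of area $a$ through $(x_i,\infty)$ lies in $\mathcal O$.

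Otherwise, there are such spheres $C_n$ which meet $\partial\mathcal O$, for neighborhoods $U^{(n)}$ shrinking to $\Delta$. By Bishop's compactness and extension theorems \cite{Bis}, a subsequence converges in $D_i'\times(S^2\setminus0)$ to an analytic curve of area at most $a$, whose closure in $D_i'\times S^2$ is analytic. A component through $(x_i,\infty)$ is proper over $D_i'$. It cannot cover $D_i'$, whose area exceeds $a$, so it is $F_i$. Hence the area of $C_n$ outside any neighborhood of $F_i$ tends to $0$. But the structures equal $J_0$ on a fixed neighborhood of $\partial\mathcal O$, where the monotonicity inequality bounds the area of $C_n$ from below. This proves the claim.

We apply it to $\mathcal O=U_2\cup(D_i''\times S^2)$, where $D_i''$ is a tiny disc around $x_i$, and $U_2\Subset U_1$ is adapted and meets the tubes inside $D_j\times B(a/8)$. The part of such a sphere in $D_i'\times(S^2\setminus\overline{B(a/8)})$ is then proper over the second factor, and has degree one for area reasons. It is thus the graph of a holomorphic map with values in $D_i''$. By Cauchy's estimates, this graph is $C^1$-close to $F_i$ over $S^2\setminus B(a/4)$.

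\emph{Existence.} A $J$-sphere in the class $[F_i]$ has minimal area, so it is simple and cannot bubble. By adjunction, it is embedded with trivial normal bundle. It is therefore regular, even with one point constraint, and by positivity of intersections it is the only one through that point \cite{Wen}. By confinement, Gromov compactness applies. So the set of $J\in\mathcal J(U)$ admitting such a sphere $C_i(J)$ through $(x_i,\infty)$ is open and closed, and it contains $J_0$.

Hence $C_i(J)$ exists for all $J\in\mathcal J(U)$ and depends continuously on $J$. These spheres are pairwise disjoint, since $F_i\cdot F_j=0$, and $C_i(g_*J_0)=g(F_i)$ for $g\in\Symp_c(U)$. We cut off the graph above so that it agrees with $F_i$ near $\infty$. This keeps the spheres symplectic and disjoint, and does not change $g(F_i)$.

\emph{Conclusion.} For a family $(g_b)$, contracting $g_{b*}J_0$ to $J_0$ now gives isotopies of symplectic discs in $U_1$, fixed outside a compact set, from $g_b(\Phi\cap U_1)$ to $\Phi\cap U_1$. Since $H^1_c$ of an open disc vanishes, they extend to compactly supported Hamiltonian isotopies of $U_1$. So we may assume that $g_b$ preserves the discs.

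The group of compactly supported area-preserving diffeomorphisms of a disc is contractible \cite{Sma}. So is the space of compactly supported maps from a disc to $\mathrm{Sp}(2,\R)\simeq S^1$. By the symplectic neighborhood theorem, we can therefore deform $g_b$ to be the identity successively on the discs, on their normal bundles, and on a neighborhood of them.
\end{proof}

\section{Proof of Proposition~\ref{prop:spectral}}\label{sec:spectral}

The complex $\Delta$ is not displaceable, but it becomes so, slice by slice, after multiplication by a torus. Let $T^2=\R^2/2\pi\Z^2$, with coordinates $z=(\theta,p)$.

\begin{lemma}\label{lem:displace}
Let $B'$ be an open ball whose closure is disjoint from $\Delta$. There is a Hamiltonian isotopy of $M\times T^2$, of arbitrarily small Hofer length, whose time-one map $\phi$ has only non-degenerate fixed points, all in $B'\times T^2$, and satisfies
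\begin{equation}\label{eq:displace}
\phi(\Delta\times z)\cap(\Delta\times z)=\emptyset\quad\text{for all }z\in T^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take the time-one map of a $C^2$-small Morse function on $M$ whose critical points lie in $B'$. Let $\psi$ be a generic Hamiltonian perturbation of it. Its fixed points are non-degenerate and lie in $B'$. The set $\psi(\Delta)\cap\Delta$ consists of finitely many points $q$, interior to $2$-cells of $\psi(\Delta)$.

Around these points, choose disjoint Darboux polydiscs $O_q$, disjoint from $B'$ and each displaced by $\psi$. Choose coordinates $(u,w)\in\C^2$ centered at $q$, such that $\psi(\Delta)\cap O_q=\{w=0\}$. Let $\chi$ be a cut-off supported in $O_q$, equal to $1$ near $q$ and independent of $w$ near $w=0$. For $\rho$ small, define on $M\times T^2$
\[F=\chi(u,w)\,\omega_{\mathrm{st}}(\rho e^{i\theta},u)\quad\text{over each }O_q,\qquad F=0\quad\text{elsewhere}.\]

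The flow of $F$ preserves $\theta$, each $O_q\times T^2$, and $\psi(\Delta)\times T^2$. An orbit which starts over $\psi(\Delta)$ and ends over $\Delta$ must therefore end over some $q$. Along such an orbit, $u(t)=\pm(t-1)\rho e^{i\theta}$, so $p$ changes by $\mp\int_0^1\partial_\theta F\,dt=\pm\rho^2/2\neq0$. Thus $\phi_F^1\circ(\psi\times\id)$ satisfies \eqref{eq:displace}. Since $\psi$ displaces each $O_q$, the $M$-coordinate is fixed only over the fixed points of $\psi$. Finally, compose with the time-one map of a Morse function on $T^2$, small enough to preserve \eqref{eq:displace}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
Put $\ell=\eta/3$. Choose small concentric Darboux balls $B'\Subset B\Subset B^+\Subset M\setminus\Delta$. As in \cite{BHS}, let $s$ be a Hamiltonian diffeomorphism of $M\times M$, supported in $B^+\times B^+$, which exchanges the two factors on $B\times B$. It is obtained by cutting off a quadratic Hamiltonian, so it is generated by an isotopy of length at most $\ell$ if the balls are small. Let $\phi$ be given by Lemma~\ref{lem:displace}, with length at most $\ell$. Put $\Theta=\phi\times\phi$ and
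\[P_t=(\id\times f_t^{-1})\circ s\circ(f_t\times\id)\circ s^{-1}.\]
We view $P_t$ as acting on $(M\times T^2)^2$, trivially on the tori.

Let $\mathcal R\subset M\times M$ be the union of the diagonal and of $\Delta\times\Delta$. The graphs of $f_t^{\pm1}$ lie within $2\delta$ of $\mathcal R$. The map $s(f_t\times\id)s^{-1}$ moves points by $O(\delta)$ near $B^+\times M$, and it equals $f_t\times\id$ elsewhere. So if $P_t(x,y)=(x',y')$, both $(x,x')$ and $(y,y')$ lie within $O(\delta)$ of $\mathcal R$. Moreover, for $\delta$ small, $P_t$ is the identity on $B'\times B'$.

By Lemma~\ref{lem:displace}, the conditions $\phi(x',z)=(x,z)$ and $(x,x')\in\mathcal R$ force $x=x'\in B'$. By compactness, for $\delta$ small, every fixed point of $\Theta P_t$ lies over $B'\times B'$. Hence $\Theta P_t$ has the same fixed points as $\Theta$, and they are non-degenerate.

Generate the isotopy $(P_t)$ by a Hamiltonian which vanishes over $B'\times B'$. Following it up to time $t$, and then following the isotopy of $\Theta$, gives a Hamiltonian whose action spectrum does not depend on $t$. By (S1) and (S2), the spectral invariants of this Hamiltonian and of its inverse are continuous functions of $t$ with values in a countable set. They are thus constant. With the obvious lifts to the universal cover, we get
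\[\wt\gamma(\Theta P_1)=\wt\gamma(\Theta)\leq2\ell .\]
Removing $\Theta$, $s$ and $s^{-1}$ changes $\wt\gamma$ by at most $4\ell$. By (S3),
\[2\wt\gamma(f_1)=\wt\gamma(f_1\times f_1^{-1}\times\id_{T^4})\leq6\ell=2\eta .\qedhere\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Proposition~\ref{prop:thin} has the following restatement:
\begin{equation}\label{eq:thin}
\parbox{0.85\textwidth}{every domain $K_0\subset M\setminus\Delta$ is contained in a domain $K_1\subset M\setminus\Delta$ such that $G_{K_1}\to G_{K_0}$ is trivial on all homotopy groups.}
\end{equation}
Indeed, take $U'=M\setminus K_0$, and $K_1$ with $M\setminus\Int K_1\subset U$. Note also that $H^1(M;\R)\to H^1(K;\R)$ is injective for all large domains $K\subset M\setminus\Delta$, since $\Delta$ has codimension two.

\subsection{Approximation by embeddings}\label{sec:approx}

Proposition~\ref{prop:LC} applies to the open set $X$ of Lemma~\ref{lem:Delta}. We transfer it to $M\setminus\Delta$ along a regular homotopy.

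Fix domains $K\subset\Int K'$ and $K'\subset\Int K''$ in $M\setminus\Delta$. By Lemma~\ref{lem:Delta}(iii) and Corollary~\ref{cor:h}(i), there is a path $\phi_t$ of symplectic immersions of a neighborhood of $K''$ in $M$, from the inclusion to an immersion $\phi_1$ into $X$. Let $L\subset X$ be a domain containing $\phi_1(K'')$ in its interior.

A \emph{chain} is a pair $c=((v_t),u)$, where $(v_t)_{t\in[0,1]}$ is a path of symplectic immersions $K''\to M$, and $u:L\to M$ is a symplectic immersion with $v_1=u\circ\phi_1$. Let $\mathcal C(L)$ be the space of chains. The group $G$ acts on it by composition. It has a base point $c_0=((\phi_t),\mathrm{incl})$. We say that $c$ is \emph{$\delta$-close to} $h\in\overline G$ if the maps constituting $h^{-1}c$ are uniformly $\delta$-close to those of $c_0$.

\begin{lemma}\label{lem:chains}
Let $L$ and $\delta>0$ be given.
\begin{enumerate}[label=\emph{(\roman*)}]
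\item There are $L'\supset L$ and $\eps>0$ such that every sphere in $\mathcal C(L')$ which is $\eps$-close to $\id$ contracts to $c_0$ in $\mathcal C(L)$, while staying $\delta$-close to $\id$.
\item For every $n$, there are $L'\supset L$ and $\eps>0$ with the following property. Let $(P,P_0)$ be a compact polyhedral pair of dimension at most $n$, and let $h:P\to\overline G$ be continuous. Then every map $P_0\to\mathcal C(L')$ which is pointwise $\eps$-close to $h$ extends to a map $P\to\mathcal C(L)$ which is pointwise $\delta$-close to $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By fact (c) of Section~\ref{sec:small}, we can write $v_t=\phi_t\circ e_t$, with $e_t$ close to the inclusion and $e_1=\phi_1^*u$. Replace $e_t$ by $e_{\max(t,s)}$, with $s$ going from $0$ to $1$. The chain is now $((\phi_t\circ\phi_1^*u),u)$, which is determined by $u$. Contract $u$ by Proposition~\ref{prop:LC}.

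(ii) Subdivide $P$ so that $h$ is almost constant on each simplex. At a vertex outside $P_0$, take the chain $fc_0$, with $f\in G$ close to the value of $h$. Then extend over the skeleta in turn. For each simplex, choose $f\in G$ close to the values of $h$ on it, and apply (i) to the chains $f^{-1}c$ on its boundary. There are $n$ steps, and the domains and constants are chosen backwards from the last one.
\end{proof}

We next turn chains into elements of $\E(K)$. Let $c$ be $\delta$-close to $h$, with $\delta$ small. Choose $f\in G$ such that $h^{-1}f$ is $\delta$-close to $\id$, and let $\xi\in Q_{K'}$ be the class of $\Fl(f^{-1}v_0|_{K'})$. It does not depend on $f$, since changing $f$ adds a class defined on $M$. It depends continuously on $(c,h)$, and it tends to $0$ with $\delta$ by Lemma~\ref{lem:flux}.

Represent the elements $\xi$ of $Q_{K'}$ linearly by closed $1$-forms on $K'$, and let $\psi_\xi$ be the time-one maps of the dual vector fields. We set
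\[[c,h]=v_0\circ\psi_{-\xi}|_K .\]
By fact (a), this is a symplectic embedding. The map $h^{-1}[c,h]$ tends uniformly to the inclusion with $\delta$, and $\Fl(f^{-1}[c,h])$ vanishes in $Q_K$. If $c=fc_0$, then $[c,h]=f|_K$. By isotopy extension, a family of pairs $(c,h)$ over a connected polyhedron, one of which is of this last form, thus yields a continuous map to $\E(K)$.

\begin{prop}\label{prop:contract}
For every domain $K_0\subset M\setminus\Delta$ and every $\delta>0$, there is $\eps>0$ with the following property. Every sphere in $G$, of any dimension, whose elements are $\eps$-close to $\id$ in the $C^0$ distance, can be contracted to $\id$ through symplectomorphisms which move the points of $K_0$ by less than $\delta$.
\end{prop}

\begin{proof}
Let $K=K_1$ be given by \eqref{eq:thin}, and let $(f_b)$ be the sphere. By Lemma~\ref{lem:chains}(i), the chains $f_bc_0$ contract while staying close to $\id$. Applying $[\,\cdot\,,\id]$ gives a $C^0$-small contraction of $f_b|_{K_1}$ in $\E(K_1)$. Lift it to $G$. This deforms the sphere into $G_{K_1}$, and the result contracts in $G_{K_0}$.
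\end{proof}

In particular, every $C^0$-small $f\in G$ is the endpoint of a symplectic isotopy $(f_t)$, starting at $\id$, which is small on a large domain $K_0$. The flux of $(f_s)_{s\leq t}$ restricts on $K_0$ to $\Fl(f_t|_{K_0})$. It is therefore small for all $t$, by Lemma~\ref{lem:flux}, and it equals $\Fl(f)$ for $t=1$. If $f$ is Hamiltonian, this class belongs to the flux group, which is discrete by Ono's theorem \cite{Ono}. Hence
\begin{equation}\label{eq:ono}
\Fl(f)=0\quad\text{for every $f\in\Ham(M,\omega)$ which is $C^0$-close enough to $\id$.}
\end{equation}

\subsection{Proof of Theorem~\ref{theo:gamma}}

Let $\eta>0$, and let $\delta$ be given by Proposition~\ref{prop:spectral}. Choose a large domain $K_0\subset M\setminus\Delta$ whose interior contains all points at distance at least $\delta/2$ from $\Delta$. Let $f\in\Ham(M,\omega)$ be $C^0$-small, and let $(f_t)$ be the isotopy above, which is as small as we wish on $K_0$. By fact (a), $f_t(K_0)$ contains all points at distance at least $\delta/2$ from $\Delta$. So, for every $x$, either $d(x,f_t(x))<\delta/2$, or both $x$ and $f_t(x)$ lie within $\delta/2$ of $\Delta$.

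Compose $f_t$ on the left with the time-one map of the vector field dual to the harmonic form whose class is opposite to the flux of $(f_s)_{s\leq t}$. These maps move points by less than $\delta/2$, and by \eqref{eq:ono} the last one is the identity. We obtain a Hamiltonian isotopy from $\id$ to $f$ which satisfies the assumption of Proposition~\ref{prop:spectral}. Hence $\gamma(f)\leq\eta$.

Thus $\gamma$ is continuous at the identity, and everywhere by the triangle inequality. A sequence in $\Ham(M,\omega)$ which converges in $\Hambar(M,\omega)$ is then $\gamma$-Cauchy, and this defines the extension of $j$. \hfill$\square$

\subsection{Proof of Theorem~\ref{theo:split}}

By Proposition~\ref{prop:contract}, the identity component $G_0$ of $G$ is $C^0$-open. So its closure is an open normal subgroup of $\overline G$, with quotient $G/G_0=\pi_0(G)$. This gives the left inverse for $k=0$.

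Let $k\geq1$. Choose a large domain $K_0$, and then $K_1$ and $K_2$ by applying \eqref{eq:thin} twice. Consider the exact sequences of the fibrations $G_{K_i}\to G\to\E(K_i)$. Since $\pi_k(G_{K_1})\to\pi_k(G)$ is trivial, the restriction morphism
\[\mathrm{res}:\pi_k(G)\to\pi_k(\E(K_1))\]
is injective. Since $\pi_{k-1}(G_{K_2})\to\pi_{k-1}(G_{K_1})$ is trivial, its image contains the image of $\pi_k(\E(K_2))$.

We apply Section~\ref{sec:approx} with $K=K_2$. Fix $L$ and a small $\delta$, and let $L'$ and $\eps$ be given by Lemma~\ref{lem:chains}(ii) for $n=k+1$. Let $h:(D^k,\partial D^k)\to(\overline G,\id)$ be continuous. By another application of the same lemma, the constant chain $c_0$ on $\partial D^k$ extends to a map $c:D^k\to\mathcal C(L')$ which is $\eps$-close to $h$. Then $[c,h]$ represents a class in $\pi_k(\E(K_2))$.

By the choice of $L'$ and $\eps$, applied over $D^k\times[0,1]$, this class depends only on the homotopy class of $h$. It is additive under concatenation. Restricting it to $K_1$ and applying $\mathrm{res}^{-1}$, we obtain a morphism
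\[\rho:\pi_k(\overline G)\to\pi_k(G).\]
If $h$ is a continuous map into $G$, we may take $c=hc_0$, and then $[c,h]=h|_{K_2}$. So $\rho$ is a left inverse of $\pi_k(G)\to\pi_k(\overline G)$.

We turn to the Hamiltonian group. For $k\geq2$, we have $\pi_k(\Ham(M,\omega))=\pi_k(G)$, and there is nothing more to prove. For $k=1$, the group $\pi_1(\Ham(M,\omega))$ is the kernel of the flux on $\pi_1(G)$. So we must check that $\rho[h]$ has zero flux when $h$ is a loop in $\Hambar(M,\omega)$.

Put $e_t=[c_t,h_t]$. Choose a fine subdivision $0=t_0<\dots<t_m=1$ and Hamiltonian diffeomorphisms $f_i$ close to $h_{t_i}$, with $f_0=f_m=\id$. The flux of the loop $(e_t)$ is
\[\sum_i\Big(\Fl(f_i^{-1}e_{t_{i+1}})-\Fl(f_i^{-1}e_{t_i})\Big)=\sum_i\Fl(f_i^{-1}f_{i+1})|_{K_2},\]
which vanishes by \eqref{eq:ono}. Since $H^1(M;\R)\to H^1(K_1;\R)$ is injective, $\rho[h]$ has zero flux. \hfill$\square$

\end{document}
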